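# The sharp regularity threshold for unconditional uniqueness of the cubic Gross–Pitaevskii hierarchy in dimensions d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hong, Taliaferro and Xie proved unconditional uniqueness for the cubic Gross–Pitaevskii hierarchy on $\mathbb R^d$, $d\ge3$, at every regularity $s>s_c=(d-2)/2$. We show that in the defocusing case uniqueness holds if and only if $s\ge s_c$. It fails at every $s<s_c$ for both signs of the interaction, already for factorized solutions. In particular, for $d\ge5$ the defocusing cubic Schrödinger equation has a continuum of solutions in $C_t(H^1\cap L^4)$ with the same initial datum, all conserving mass and energy.

## 1. Introduction

Let $d\ge3$, $s_c=(d-2)/2$ and $F(u)=|u|^2u$. We consider
$$i\partial_tu+\Delta u=\lambda F(u),\tag{NLS}$$
with $\lambda=1$ (defocusing) or $\lambda=-1$ (focusing), and the hierarchy
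$$\gamma^{(k)}(t)=\mathcal U^{(k)}(t)\gamma^{(k)}(0)-i\lambda\sum_{j=1}^k\int_0^t\mathcal U^{(k)}(t-\tau)B_{j;k+1}\gamma^{(k+1)}(\tau)\,d\tau.\tag{GP}$$
Here $\mathcal U^{(k)}$ is the free evolution and $B_{j;k+1}\gamma=\operatorname{Tr}_{k+1}[\delta(x_j-x_{k+1}),\gamma]$.

As in [HTX], a *solution in $L^\infty_t\mathfrak H^s$* is a solution of (GP) that is admissible or a limiting hierarchy at each time and satisfies, for some $M$,
$$\sup_t\operatorname{Tr}|S^{(k,s)}\gamma^{(k)}(t)|\le M^{2k}\quad\text{for all }k,\qquad S^{(k,s)}=\prod_{j=1}^k\langle\nabla_{x_j}\rangle^s\langle\nabla_{x_j'}\rangle^s.$$
The quantum de Finetti theorem gives
$$\gamma^{(k)}(t)=\int|\varphi\rangle\langle\varphi|^{\otimes k}\,d\mu_t(\varphi)$$
for a unique phase-invariant probability measure $\mu_t$, carried by $\{\|\varphi\|_{H^s}\le M\}$. Under this integral, $B_{j;k+1}$ removes the last factor and replaces the $j$-th by $|F(\varphi)\rangle\langle\varphi|-|\varphi\rangle\langle F(\varphi)|$.

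### Previous results

Extending [CHPS], Hong, Taliaferro and Xie [HTX] proved uniqueness in $L^\infty_t\mathfrak H^s$ for $s>s_c$ when $d\ge3$, and for $s\ge d/6$ when $d=1,2$. Ammari, Liard and Rouffort [ALR] showed that uniqueness of $L^\infty_tH^s$ solutions of (NLS) implies uniqueness for (GP).

At $s=s_c$, uniqueness for (NLS) is known among solutions that are *continuous in time*. See Chen, Shen and Zhang [CSZ] and the references there for $d\ge4$, and Luo and Zheng [LZ] for $d=3$. The critical hierarchy theorems of [CH, CSZ] assume uniform smallness of high frequencies. Chen, Holmer and Shen [CHS] removed these assumptions in the defocusing energy-critical case, using the conserved energy. Together with [ALR], this settles the defocusing endpoint for $d=4$.

Below $s_c$ there is norm inflation [CCT], which does not decide uniqueness. Non-uniqueness is known on the circle for generalized interpretations of the nonlinearity [Ch, P], and for weak solutions of the focusing mass-critical equation [T]. See also the counterexample for a critical hierarchy in [ALR]. We know of no earlier non-uniqueness theorem for the defocusing equation or hierarchy on $\mathbb R^d$.

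### New results

**Theorem A.** *Let $d\ge3$, $\lambda=\pm1$ and $0\le s<s_c$. There are $T>0$, a compactly supported $u_0\in H^s$ that is smooth away from the origin, and solutions $u_\sigma\in C([0,T];H^s)$ of (NLS), $\sigma\in[0,1]$, such that*
$$u_\sigma(0)=u_0,\qquad \|u_\sigma(t)\|_{L^2}=1,\qquad F(u_\sigma)\in L^1([0,T];H^s).$$
*The functions $|u_\sigma|$ are pairwise distinct on every time interval $[0,\varepsilon]$. If $d\ge5$ and $s\ge d/4$, every $u_\sigma$ conserves energy.*

*Consequently $|u_\sigma\rangle\langle u_\sigma|^{\otimes k}$ gives a continuum of admissible solutions of (GP) in $L^\infty_t\mathfrak H^s$ with the same initial data.*

These hierarchies even satisfy $\int_0^T\operatorname{Tr}|S^{(k,s)}B_{j;k+1}\gamma^{(k+1)}|\,dt\le C^k$. So the collision term has its ordinary meaning, and a Klainerman–Machedon type bound does not restore uniqueness.

**Theorem B.** *Let $d\ge3$ and $\lambda=1$. Solutions of (NLS) in $L^\infty_tH^{s_c}$, and solutions of (GP) in $L^\infty_t\mathfrak H^{s_c}$, are uniquely determined by their initial data.*

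**Corollary.** *For $d\ge3$ and $s\ge0$, unconditional uniqueness for the defocusing hierarchy holds in $L^\infty_t\mathfrak H^s$ if and only if $s\ge s_c$.*

Theorem A is new in every dimension. Theorem B is new for $d=3$ and $d\ge5$. In the focusing case, Theorem A and [HTX] decide every $s\ne s_c$. We do not settle the focusing endpoint, and we do not treat $d=1,2$.

### Method

The datum in Theorem A consists of two wave packets, called *pumps*, at each dyadic scale. The $k$-th pair collides at a time $t_k$, with $t_k\to0$ as $k\to\infty$. A weak *signal* entering a collision generates an amplified signal by four-wave resonance, and the new signal is aimed at the next, larger collision. The signal may therefore be absent, or it may emerge from $k=\infty$.

Instability at $t=0$ as a source of non-uniqueness is an idea from fluid mechanics [JS, ABC], as is a cascade from infinite frequency [CP]. Chains of resonant rectangles appear in [CKSTT]. We use multiphase geometric optics (cf. [CDS]), and Grenier's idea [G] of overcoming a crude Gronwall bound with a very accurate approximate solution.

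Sections 2–4 prove Theorem A. Sections 5–6 prove Theorem B.

## 2. Geometry

Fix $0\le s<s_c$. For $\nu>2$ put
$$R=2\nu,\qquad q=2/\nu<1,\qquad D(t,x)=(Rt,2x).$$
Choose $\nu$ so close to $2$ that
$$\beta:=R^{1/2}2^{-d/2}\nu^s<1,\qquad \nu^{d/2+1/4}<R^{(d-1)/2}.\tag{2.1}$$
This is possible because both inequalities hold at $\nu=2$.

### Waves and tubes

For $k\in\mathbb Z$ and $t\ge0$ let
$$w_k(t)=2^{-k}+\nu^kt,\qquad f_k=\frac{(x_1-2^{-k})^2}{4(t+R^{-k})},\qquad g_k=\sum_{l=2}^d\frac{(x_l-2^{-k})^2}{4(t+R^{-k})}.$$
A *wave* is a function $\phi_{ij}=f_i+g_j$ with $|i-j|\le1$. It is a *signal* if $i=j$ and a *pump* otherwise. For a real function $\phi$ write
$$E_\phi=\partial_t\phi+|\nabla\phi|^2,\qquad X_\phi=\partial_t+2\nabla\phi\cdot\nabla,\qquad L_\phi=X_\phi+\Delta\phi,$$
so that
$$(i\partial_t+\Delta)(ae^{i\phi})=(-E_\phi a+iL_\phi a+\Delta a)e^{i\phi}.\tag{2.2}$$
We abbreviate the subscript $\phi_{ij}$ to $ij$.

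Every wave has $E_\phi=0$. Its *rays*, the integral curves of $X_{ij}$, are the lines on which the *labels*
$$y_1=\frac{x_1-2^{-i}}{w_i(t)},\qquad y_l=\frac{x_l-2^{-j}}{w_j(t)}\quad(l\ge2)$$
are constant. Moreover $L_{ij}=\mathcal J_{ij}X_{ij}\mathcal J_{ij}^{-1}$, where $\mathcal J_{ij}=w_i^{-1/2}w_j^{-(d-1)/2}$.

For a small $\rho>0$ let
$$I_k(t)=\{2^{-k}+w_k(t)y:\ |y-1|\le\rho\}.$$
For $i\ne j$, the centres of $I_i(t)$ and $I_j(t)$ coincide at the time
$$t_{ij}=2\,\frac{2^{-i}-2^{-j}}{\nu^j-\nu^i}=2R^{-(i+j)/2}\Psi(|i-j|),\qquad \Psi(n)=\frac{\sinh(\frac n2\log2)}{\sinh(\frac n2\log\nu)}.\tag{2.3}$$
The function $\Psi$ is strictly decreasing, because $z\coth z$ is increasing. Also $t_{ij}$ is strictly decreasing in each index, because $-t_{ij}/2$ is a chord slope of the strictly convex function $z\mapsto z^{-\log2/\log\nu}$.

In particular $R^{-1}t_{01}=t_{12}<t_{02}<t_{01}$. We also have $w_1(t_{01})-w_0(t_{01})=\frac12$. Hence we can fix compact intervals $J=[t_-,t_+]$ and $J'$ in $(0,\infty)$, containing $t_{01}$ and $t_{02}$ respectively in their interiors, such that all the intervals $R^{-k}J$, $R^{-k}J'$ are disjoint and
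$$\kappa:=w_0(t_+)/w_1(t_-)<1.\tag{2.4}$$

The *tube* of a wave is
$$\Omega_{ij}=\{(t,x):\ t\ge0,\ x\in I_i(t)\times I_j(t)^{d-1}\},$$
except that for the signal $\phi_{kk}$ we also require $t\ge R^{-k}t_-$. Note that $\Omega_{i+1,j+1}=D^{-1}\Omega_{ij}$.

We call the following sets of waves *groups*:

- the rectangle $\{\phi_{ij}:i,j\in\{k,k+1\}\}$, with time interval $R^{-k}J$;
- each of the pairs $\{\phi_{k,k+1},\phi_{k+2,k+1}\}$ and $\{\phi_{k+1,k},\phi_{k+1,k+2}\}$, with time interval $R^{-k}J'$.

**Lemma 1.** *If $\rho$ is small, the tubes of two distinct waves meet only if the waves belong to a common group, and only in the interior of its time interval.*

*Proof.* Let the waves be $\phi_{ij}$ and $\phi_{i'j'}$. By scaling we may assume $\min(i,j)=0\le n=\min(i',j')$. Put
$$\mathbf a=2(2^{-i}-2^{-i'},\,2^{-j}-2^{-j'}),\qquad \mathbf b=\nu^{-n}(\nu^{i'}-\nu^i,\,\nu^{j'}-\nu^j).$$
If the tubes meet at time $t$, then with $z=\nu^nt$,
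$$|\mathbf a-z\mathbf b|\le C\rho(1+z),\tag{2.5}$$
where $C$ is independent of $n$.

If both waves are signals, (2.5) gives $t=t_{0n}(1+O(\rho))$ uniformly in $n$. For $n=1$ this is the claim. For $n\ge2$ it contradicts $t\ge t_-$, since $t_{0n}\le t_{02}<t_-$.

Now let $e=j-i$ and $e'=j'-i'$ be not both zero. If $i=i'$, or $j=j'$, or $(i',j')=(j,i)$, the waves belong to a common group. In these finitely many cases, (2.5) puts $t$ in the interior of its time interval.

In the remaining cases $t_{ii'}\ne t_{jj'}$. If $ee'\ge0$, this follows from monotonicity in each index. If $e=-e'$, it follows from (2.3), because $i+i'=j+j'$ and $|i-i'|\ne|j-j'|$. So $\mathbf a$ and $\mathbf b$ are linearly independent.

As $n\to\infty$ with $e,e'$ fixed, these vectors converge to nonzero multiples of $(1,2^{-e})$ and $(1,\nu^{e'})$. The limits are also independent, since $\nu>2$. Thus $|\mathbf a-z\mathbf b|\ge c(1+z)$ uniformly, which contradicts (2.5) for small $\rho$. ∎

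Fix such a $\rho$, with also $\nu(1-\rho)>1+\rho$.

### Harmonics

A *harmonic* of a group is an integer combination of its waves, with coefficients summing to one, that is not itself a wave. We treat it as a formal combination of the $f_i$ and $g_j$. Its region $\Omega_\phi$ is the compact set defined by three conditions:

- $t$ lies in the time interval of the group;
- $x_1\in I_i(t)$ for every $f_i$ occurring in $\phi$;
- $x_2,\dots,x_d\in I_j(t)$ for every $g_j$ occurring in $\phi$.

This region lies in at least two tubes of the group.

The harmonics of a rectangle are
$$\phi=f_k+g_k+m_1(f_{k+1}-f_k)+m_2(g_{k+1}-g_k),\qquad(m_1,m_2)\in\mathbb Z^2\setminus\{0,1\}^2.\tag{2.6}$$
For these,
$$E_\phi=m_1(m_1-1)|\nabla(f_{k+1}-f_k)|^2+m_2(m_2-1)|\nabla(g_{k+1}-g_k)|^2.$$
For a pair there is one such term, with $k+2$ in place of $k+1$. When $x_1\in I_k(t)$ we have $2\partial_{x_1}f_k\in\nu^k[1-\rho,1+\rho]$, and these intervals are disjoint for different $k$. The same holds for $g_k$. Hence
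$$E_\phi>0\ \text{ on }\Omega_\phi\ \text{ for every harmonic }\phi.\tag{2.7}$$

Waves and harmonics are called *phases*. The *level* of a phase is the least index occurring in it. Raising all indices by one gives a phase $\phi^+=q^{-1}\phi\circ D$ with region $D^{-1}\Omega_\phi$.

By Lemma 1, distinct phases whose regions contain a given point all come from one group. Their levels differ by at most one, and we have the following closure property:

> If $\Omega_{\phi_1}\cap\Omega_{\phi_2}\cap\Omega_{\phi_3}\ne\emptyset$, then $\phi_1-\phi_2+\phi_3$ is a phase whose region contains this intersection.

## 3. A family of formal solutions

We seek a formal solution $\sum_{n\ge0}\sum_\phi a_{n,\phi}e^{i\phi}$, with $a_{n,\phi}$ smooth, supported in $\Omega_\phi$, and satisfying
$$a_{n,\phi^+}=q^nR^{1/2}\,a_{n,\phi}\circ D.\tag{3.1}$$
For each order $n$ and each level, only finitely many amplitudes will be nonzero. In view of (2.2) we impose, with $a_{-1,\phi}=0$,
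$$-E_\phi a_{n+1,\phi}+iL_\phi a_{n,\phi}+\Delta a_{n-1,\phi}=\lambda\sum_{\substack{n_1+n_2+n_3=n\\ \phi_1-\phi_2+\phi_3=\phi}}a_{n_1,\phi_1}\overline{a_{n_2,\phi_2}}\,a_{n_3,\phi_3}.\tag{3.2}$$
Under $\phi\mapsto\phi^+$, every term is composed with $D$ and multiplied by $q^nR^{3/2}$. So (3.1) is consistent with (3.2).

### The pumps

At order zero only pumps are present. Write $p_\phi=a_{0,\phi}$ and $V=\sum_\phi|p_\phi|^2$. At most two pumps are present at any point, and their integer combinations are never signals. Thus, for waves and $n=0$, (3.2) reduces to
$$iL_\phi p_\phi=\lambda(2V-|p_\phi|^2)p_\phi.\tag{3.3}$$

Let $\chi\in C^\infty(\mathbb R)$ be positive on $(1-\rho,1+\rho)$ and zero elsewhere, and let $A\ge0$. For the two pumps $\phi_{01},\phi_{10}$ of level zero, set
$$|p_\phi|=A\,\mathcal J_\phi\prod_{l=1}^d\chi(y_l).$$
By (3.1) this determines all the moduli, and hence $V$. On $\Omega_\phi$ let
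$$X_\phi\Theta_\phi=\lambda(2V-|p_\phi|^2),\qquad\Theta_\phi|_{t=0}=0.$$
Then (3.3) is solved by
$$p_{01}=|p_{01}|\,e^{i\omega(y_1,y_2)-i\Theta_{01}},\qquad p_{10}=|p_{10}|\,e^{-i\Theta_{10}}$$
and their rescalings. The constant $A$ and the smooth real function $\omega$ are chosen in Lemma 2.

### The transfer operator

For $t\in J$, the linearized equations for the amplitudes $a$ of $\phi_{11}$ and $b$ of $\phi_{00}$ are
$$iL_{11}a=2\lambda(Va+p_{01}p_{10}\bar b),\qquad iL_{00}b=2\lambda(Vb+p_{01}p_{10}\bar a).\tag{3.4}$$
They are posed on $\Omega_{11}$ and $\Omega_{00}$ respectively. The coupling $p_{01}p_{10}$ is smooth and supported in $\Omega_{00}\cap\Omega_{11}$.

Let $Q=I_1(t_-)^d$. For $\zeta\in C^r(Q)$, solve (3.4) by iteration along rays, with $a(t_-)=\zeta$ and $b(t_-)=0$. Continue $b$ from $t_+$ to $Rt_-$ by $L_{00}b=0$. Since $2Q=I_0(Rt_-)^d$, we may define
$$\mathcal T\zeta(x)=R^{1/2}b(Rt_-,2x),\qquad x\in Q.$$
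This is a bounded real-linear operator on $C^r(Q)$.

Let $C_Q^\infty$ be the space of smooth functions on $\mathbb R^d$ supported in $Q$. Then $\mathcal T$ maps $C^\infty(Q)$ into $C_Q^\infty$, because $b$ has zero data and its source extends smoothly by zero.

**Lemma 2.** *There are $A$, $\omega$ and an integer $m\ge1$ such that $\zeta_*=q^m\mathcal T\zeta_*$ for some nonzero $\zeta_*\in C_Q^\infty$, and $1-q^n\mathcal T$ is bijective on $C_Q^\infty$ for all $n>m$.*

*Proof.* **Step 1: phase matching.** The plane $\Pi=\{(t,x):x_1=\dots=x_d\}$ is a union of rays of either signal. For $t\in J$ define $\theta_0,\theta_1$ by
$$X_{kk}\theta_k=2\lambda V,\qquad\theta_1(t_-)=0,\qquad\theta_0(t_+)=0.$$
Then $\tilde a=e^{i\theta_1}a$ and $\tilde b=e^{i\theta_0}b$ satisfy
$$L_{11}\tilde a=\Gamma\,\overline{\tilde b},\qquad L_{00}\tilde b=\Gamma\,\overline{\tilde a},\qquad\Gamma=-2i\lambda\,p_{01}p_{10}\,e^{i(\theta_0+\theta_1)}.\tag{3.5}$$

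The set $\Pi\cap\Omega_{01}$ lies in all four tubes of the rectangle. It is smoothly parametrized by the labels $(y_1,y_2)\in[1-\rho,1+\rho]^2$ of $\phi_{01}$. Indeed, the condition $1+w_0(t)y_1=\frac12+w_1(t)y_2$ gives
$$t=\frac{1+2y_1-y_2}{2(\nu y_2-y_1)}.\tag{3.6}$$
Define $\omega(y_1,y_2)$ to be the value at the corresponding point of
$$\lambda\pi/2+\Theta_{01}+\Theta_{10}-\theta_0-\theta_1.$$
This is not circular, since the four functions depend only on the moduli of the pumps. With this choice $\Gamma=2|p_{01}p_{10}|\ge0$ on $\Pi$. The operator $\mathcal T=\mathcal T_A$ depends continuously on $A$ in operator norm on each $C^r(Q)$, and $\mathcal T_0=0$.

**Step 2: positivity.** Identify the diagonal of $Q$ with $[1-\rho,1+\rho]$ through the label. On $\Pi$, the real parts of $\tilde a$ and $\tilde b$ solve (3.5) with nonnegative coupling. Therefore
$$\operatorname{Re}\mathcal T_A\zeta\big|_{\rm diag}=\mathcal P_A\big(\operatorname{Re}\zeta|_{\rm diag}\big)$$
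for a positivity-preserving operator $\mathcal P_A$.

Let $Y=[1-\rho/2,1+\rho/2]$. By (3.6), a ray of $\phi_{00}$ in $\Pi$ with label in $Y$ crosses rays of $\phi_{11}$ with labels in $Y$ during a time interval of length bounded below. At those points $\Gamma\gtrsim A^2$. Free transport and rescaling preserve labels. Keeping only the first iterate in (3.5), we get
$$\min_Y\mathcal P_Av\ge cA^2\min_Yv\qquad(v\ge0),\tag{3.7}$$
with $c>0$ independent of $A$. Define $A_1$ by $qcA_1^2=1$, and from now on take $A\in[0,A_1]$.

**Step 3: the Fredholm property.** Let $|\cdot|_r$ be the largest supremum norm of a spatial derivative of order $r$. We have
$$\partial_x^\alpha L_{kk}=\Big(L_{kk}+\frac{|\alpha|}{t+R^{-k}}\Big)\partial_x^\alpha,$$
and the extra term is a damping term. Differentiating (3.4) and applying Gronwall's inequality along rays gives, by induction on $r$,
$$|a(t)|_r+|b(t)|_r\le C|\zeta|_r+C_r\|\zeta\|_{C^{r-1}}\qquad(t\in J),$$
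with $C$ independent of $r$.

The function $\mathcal T\zeta$ is a fixed multiple of $b(t_+,\cdot)$ composed with an affine map of slope $\kappa$. So we obtain the Lasota–Yorke type inequality
$$|\mathcal T\zeta|_r\le C\kappa^r|\zeta|_r+C_r\|\zeta\|_{C^{r-1}}.$$
By (2.4), there is $r_0$ such that for $r\ge r_0$ and $z\in[0,1]$,
$$\|\zeta\|_{C^r}\lesssim_r\|(1-z\mathcal T)\zeta\|_{C^r}+\|\zeta\|_{C^{r-1}}.$$
The embedding $C^r(Q)\subset C^{r-1}(Q)$ is compact. Hence $1-z\mathcal T$ has closed range and finite-dimensional kernel. By homotopy to $z=0$, it is Fredholm of index zero.

For $r'\ge r\ge r_0$, the space $C^{r'}(Q)$ is dense in $C^r(Q)$. So the cokernel on $C^{r'}$ has dimension at least that of the cokernel on $C^r$. Since both indices vanish, the two kernels coincide. Thus the kernel consists of smooth functions.

**Step 4: an eigenvalue.** Suppose $1-q\mathcal T_A$ is invertible on $C^{r_0}(Q)$ for every $A\in[0,A_1]$. Let $v_A$ be the real part of $(1-q\mathcal T_A)^{-1}1$ on the diagonal. Then
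$$v_A=1+q\mathcal P_Av_A.$$
The number $\min v_A$ is continuous in $A$ and equals $1$ at $A=0$. By positivity it cannot lie in $[0,1)$. Hence $v_A\ge1$ for all $A$. At $A=A_1$, (3.7) now gives $\min_Yv_A\ge1+\min_Yv_A$, which is absurd.

So we can fix $A$ for which $1-q\mathcal T$ has nontrivial kernel. For large $n$, the operator $1-q^n\mathcal T$ is invertible on $C^{r_0}(Q)$. Let $m$ be the largest $n$ for which it has nontrivial kernel. For $n>m$ it is injective, hence bijective, on every $C^r(Q)$ with $r\ge r_0$. The lemma follows because $\mathcal T C^\infty(Q)\subset C_Q^\infty$. ∎

### All orders

**Proposition 3.** *For each $\sigma\in[0,1]$ there is a solution of (3.1)–(3.2), with the order-zero amplitudes above, such that*
$$a_{n,\phi_{11}}=0\quad(n<m),\qquad a_{m,\phi_{11}}(t_-)=\sigma\zeta_*.$$
*For phases of level zero, uniformly in $\sigma$,*
$$|\partial_x^\alpha a_{n,\phi}(t,x)|\le C_{n,\alpha}\min(1,t)^n(1+t)^{-d/2}.\tag{3.8}$$

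*Proof.* Let $n\ge1$, and suppose the amplitudes of order less than $n$ are known.

*Harmonics.* By (2.7), equation (3.2) at order $n-1$ determines $a_{n,\phi}$. The closure property gives the required support.

It remains to solve (3.2) at order $n$ for the waves. An unknown amplitude enters the cubic sum only together with two pumps of order zero. In the coordinates (2.6), pumps have $m_1+m_2$ odd and signals have $m_1+m_2$ even. So the unknown pump amplitudes and the unknown signal amplitudes decouple. All other terms form known smooth sources $G_\phi$ supported in $\Omega_\phi$.

*Pumps.* With $\varrho_\psi=2\operatorname{Re}(\bar p_\psi a_{n,\psi})$, the equations are
$$iL_\phi a_{n,\phi}=\lambda(2V-|p_\phi|^2)a_{n,\phi}+\lambda\Big(2\sum_\psi\varrho_\psi-\varrho_\phi\Big)p_\phi+G_\phi.$$
First solve them without the middle term, with zero data at $t=0$, and compute the $\varrho_\psi$ from the result. Then add $-i\vartheta_\phi p_\phi$, where
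$$X_\phi\vartheta_\phi=\lambda\Big(2\sum_\psi\varrho_\psi-\varrho_\phi\Big),\qquad\vartheta_\phi|_{t=0}=0.$$
Since $\vartheta_\phi$ is real, this leaves the $\varrho_\psi$ unchanged and solves the full system. The procedure respects (3.1).

*Signals.* Given $\zeta\in C_Q^\infty$, solve (3.4) with the sources added and with data $(a,b)(t_-)=(\zeta,0)$. After $t_+$, the tube $\Omega_{11}$ meets no other tube, and $\Omega_{00}$ meets none up to time $Rt_-$. So we continue $a$ to $[t_+,\infty)$ and $b$ to $[t_+,Rt_-]$ by $iL_{11}a=G_{11}$ and $iL_{00}b=G_{00}$. Condition (3.1) at time $t_-$ reads
$$(1-q^n\mathcal T)\zeta=\zeta_n,\tag{3.9}$$
where $\zeta_n\in C_Q^\infty$ depends linearly on the sources.

If $\zeta$ solves (3.9), define
$$a_{n,\phi_{00}}=\begin{cases}0,&t\le t_-,\\ b,&t_-\le t\le Rt_-,\\ q^{-n}R^{-1/2}a\circ D^{-1},&t\ge Rt_-.\end{cases}$$
The pieces agree at the junctions and solve the same smooth transport equation near each junction. So this function is smooth. Define the other signals by (3.1). Then (3.2) holds for all signals.

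*Solving (3.9).* Call a phase *pure* if it is an integer combination of the pumps of one group. Pure phases are closed under the cubic interaction, and signals are not pure. Suppose only pure phases occur below order $n$. Then the harmonics of order $n$ are pure, and the signal sources of order $n$ vanish.

We may therefore take $\zeta=0$ for $n<m$, and $\zeta=\sigma\zeta_*$ for $n=m$. For $n>m$, Lemma 2 solves (3.9) uniquely. Every amplitude is a polynomial in $\sigma$, so all bounds are uniform in $\sigma$.

*The bound (3.8).* Only pumps near $t=0$ and waves near $t=\infty$ need attention. There the tube meets no other tube. As a function of $(t,y)$, the amplitude $\tilde a_n=\mathcal J_{ij}^{-1}a_{n,\phi_{ij}}$ satisfies
$$i\partial_t\tilde a_n=-\Big(w_i^{-2}\partial_{y_1}^2+w_j^{-2}\sum_{l\ge2}\partial_{y_l}^2\Big)\tilde a_{n-1}+\lambda\mathcal J_{ij}^2\sum_{n_1+n_2+n_3=n}\tilde a_{n_1}\overline{\tilde a_{n_2}}\tilde a_{n_3}.$$
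The coefficients are bounded and integrable in $t$, the modulus $|\tilde a_0|$ is constant in $t$, and $\tilde a_n(0)=0$ for $n\ge1$. Apply Gronwall's inequality, with induction on $n$ and on the number of derivatives. It shows that all $y$-derivatives of $\tilde a_n$ are bounded as $t\to\infty$ and are $O(t^n)$ as $t\to0$. ∎

## 4. Proof of Theorem A

### Approximate solutions

For a large integer $N$ let
$$U=\sum_{k\ge0}U_k,\qquad U_k=\sum_{n=0}^N\ \sum_{\operatorname{level}(\phi)=k}a_{n,\phi}e^{i\phi}.$$
We work on $[0,T]$, where $T\le1$ is small depending on $N$. We take $T$ smaller than every time in $RJ\cup RJ'$, so that the omitted negative levels do not interact with the others. All constants are uniform in $\sigma$.

At $t=0$ only the pumps of order zero are present. Hence $u_0:=U(0)$ **does not depend on $\sigma$**. It is compactly supported and smooth away from the origin.

At level zero, $\nabla\phi$ and $\nabla^2\phi$ are bounded on $\Omega_\phi$, and the time slices of $\Omega_\phi$ have volume $O((1+t)^d)$. At level $k$, each derivative costs at most a constant times $2^kq^{-k}=\nu^k$. So (3.1), (3.8) and interpolation give, for real $0\le r\le d$,
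$$\|U_k(t)\|_{H^r}\le C_NR^{k/2}2^{-kd/2}\nu^{rk},\qquad\|U_k(t)\|_{C^r}\le C_NR^{k/2}\nu^{rk}(1+R^kt)^{-d/2}.\tag{4.1}$$

By (2.1), $U\in C([0,T];H^s)$. Only neighbouring levels overlap, so the standard product estimate in $H^s\cap L^\infty$ gives
$$\|F(U)\|_{L^1_tH^s}\le C_N\sum_k\beta^k\int_0^\infty R^k(1+R^kt)^{-d}\,dt<\infty.\tag{4.2}$$

For $T$ small we also have
$$\|U(t)\|_{L^\infty}\le C_0t^{-1/2},\qquad\|U(t)\|_{C^{d/2+1/4}}\le t^{-d},\tag{4.3}$$
with $C_0$ **independent of $N$**. In the first bound, order zero contributes at most
$$C\sum_kR^{k/2}(1+R^kt)^{-d/2}\le C't^{-1/2}.$$
The higher orders carry an extra factor $C_Nq^k$, so they contribute $o(t^{-1/2})$ by dominated convergence. For the second bound, (2.1) and (4.1) give $C_Nt^{-d/2}$.

Let $\mathcal E=(i\partial_t+\Delta)U-\lambda F(U)$. Then
$$\mathcal E=\sum_{n=N}^{3N}\ \sum_{\operatorname{level}(\phi)\ge0}e_{n,\phi}e^{i\phi},$$
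where $e_{n,\phi}$ is the defect in (3.2) after the amplitudes of order greater than $N$ are deleted. At level zero,
$$|\partial_x^\alpha e_{n,\phi}|\le C_{N,\alpha}\min(1,t)^N(1+t)^{-d/2}.$$
For harmonics this holds because their regions are compact and avoid $t=0$. For waves, $e_{N,\phi}=0$, and the other defects consist of $\Delta a_{N,\phi}$ and cubic terms of total order greater than $N$, to which (3.8) applies.

Write $q=R^{-2\delta}$, with $0<\delta<1$. Then $q^k\min(1,R^kt)\le R^{-\delta k}t^\delta$. By scaling, for all large $N$,
$$\|\mathcal E(t)\|_{H^d}\le C_N\sum_{k\ge0}R^{3k/2}\nu^{dk}\big(q^k\min(1,R^kt)\big)^N\le C_N't^{\delta N}.\tag{4.4}$$

### Exact solutions

Put $s_1=d/2+1/8$ and
$$\|v\|_t=\|v\|_{H^{s_1}}+t^{-d}\|v\|_{L^2}.$$
These norms decrease in $t$, are preserved by the free flow, and satisfy $\|vv'\|_t\lesssim\|v\|_t\|v'\|_t$. The paraproduct estimate
$$\|fv\|_{H^{s_1}}\lesssim\|f\|_{L^\infty}\|v\|_{H^{s_1}}+\|f\|_{C^{d/2+1/4}}\|v\|_{L^2}$$
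and (4.3) give $\|U(t)v\|_t\lesssim t^{-1/2}\|v\|_t$. Hence, if $\|v\|_t,\|v'\|_t\le1$,
$$\|F(U+v)-F(U+v')\|_t\le C_1t^{-1}\|v-v'\|_t,\tag{4.5}$$
with $C_1$ independent of $N$.

Let $\beta_*=q^mR^{1/2}2^{-d/2}$. First choose $K\ge\max(1,2C_1)$ with $R^{-K}<\beta_*$. Then choose $N\ge m$ so that (4.4) holds and $\delta N\ge K+d$. Finally choose $T$ small.

Consider the map
$$v\longmapsto-i\int_0^te^{i(t-\tau)\Delta}\big[\lambda F(U+v)-\lambda F(U)-\mathcal E\big](\tau)\,d\tau$$
on the set of $v\in C([0,T];H^{s_1})$ with $\sup_{t>0}t^{-K}\|v(t)\|_t\le1$. By (4.5), its Lipschitz constant in this weighted norm is at most $C_1/K\le\frac12$. By (4.4), the image of $0$ has norm at most $C_NT\le\frac12$. So the map has a fixed point $v$.

The function $u_\sigma=U+v$ belongs to $C([0,T];H^s)$ and solves (NLS) with datum $u_0$. By (4.2) and (4.5), $F(u_\sigma)\in L^1_tH^s$.

### The solutions are distinct

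At time $R^{-k}t_-$, the only phase present on $2^{-k}Q$ is $\phi_{k+1,k+1}$. Proposition 3, (3.1) and the bound $\|v(t)\|_{L^2}\le t^K$ give
$$\lim_{k\to\infty}\beta_*^{-k}\,\|u_\sigma(R^{-k}t_-)\|_{L^2(2^{-k}Q)}=\sigma\|\zeta_*\|_{L^2}.$$
Thus the restriction of $|u_\sigma|$ to any interval $[0,\varepsilon]$ determines $\sigma$.

### Conservation laws and the hierarchy

Write $u=u_\sigma$. Mass is conserved, because $F(u)\in L^1_tL^2$ and $\operatorname{Im}\langle u,F(u)\rangle=0$.

Let $d\ge5$ and $s\ge d/4$. Then $u\in C_t(H^1\cap L^4)$, so the energy $H(u)=\int\frac12|\nabla u|^2+\frac\lambda4|u|^4$ is continuous in time. On $[\varepsilon,T]$ the solution is bounded, so $F(u)\in L^\infty_tH^1$ and $\partial_tu\in L^\infty_tH^{-1}$. For a smooth frequency cutoff $P$,
$$\frac{d}{dt}H(Pu)=\lambda\operatorname{Re}\langle F(Pu)-PF(u),P\partial_tu\rangle.$$
As $P\to1$, the first factor stays bounded and tends weakly to zero in $H^1$, while the second converges strongly in $H^{-1}$. By dominated convergence the energy is constant on $(0,T]$, and hence on $[0,T]$.

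The symmetry $u\mapsto\Lambda u(\Lambda^2t,\Lambda x)$ multiplies the $L^2$ norm by $\Lambda^{-s_c}$, so we can normalize the mass to one. Then $|u_\sigma\rangle\langle u_\sigma|^{\otimes k}$ is admissible. It solves (GP) by the product rule, applied to the absolutely continuous $H^s$-valued function $e^{-it\Delta}u_\sigma(t)$. The one-particle densities $|u_\sigma|^2$ are distinct. This proves Theorem A. ∎

## 5. Endpoint uniqueness for (NLS)

A *weak solution* is a weakly continuous map $u:[0,T]\to H^{s_c}$ satisfying Duhamel's formula in $\mathcal S'$. This makes sense because $H^{s_c}\subset L^2\cap L^d$. Every $L^\infty_tH^{s_c}$ solution has such a representative.

In this section $N\ge1$ is dyadic, $f_N=P_Nf$ is the inhomogeneous Littlewood–Paley decomposition, and
$$\mathcal DG(t)=\int_0^te^{i(t-\tau)\Delta}G(\tau)\,d\tau.$$
Besides the Strichartz estimates [KT], we use two known facts.

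**(L) Local theory [CW].** Each $\varphi\in H^{s_c}$ has a unique maximal strong (Strichartz) solution $\Phi_t\varphi$. The map $(t,\varphi)\mapsto\Phi_t\varphi$ is continuous into $H^{s_c}$ on its domain, which is open. The solution continues as long as its $L^{d+2}_{t,x}$ norm is finite.

**(C) Continuation.** If $\lambda=1$, a strong solution whose $H^{s_c}$ norm stays bounded as $t$ approaches a finite time extends past that time. This is due to Kenig and Merle [KM] for $d=3$, Ryckman and Visan [RV] for $d=4$, and Killip and Visan [KV] for $d\ge5$. The space-time bound of [KV] is set up for arbitrary time intervals in Section 4 of that paper.

The next lemma is a high-frequency criterion of the kind used in [CH, CSZ, CHS]. Its new case is $d=3$, where we use Besov spaces of negative order, following [FT]. It requires no continuity in time.

**Lemma 4.** *For each $M$ there is $\eta>0$ with the following property. Let $u,v$ be weak solutions on a compact interval, bounded by $M$ in $H^{s_c}$. Suppose that for some $N_0$ both $u_{>N_0}$ and $v_{>N_0}$ are bounded by $\eta$ in $H^{s_c}$. If $u$ and $v$ agree at one time, then $u=v$.*

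*Proof.* By iteration and time reversal, it suffices to assume $u(0)=v(0)$ and work on $[0,T_0]$, with $T_0$ small depending on $M$ and $N_0$. For $w=u-v$,
$$F(u)-F(v)=(|u|^2+|v|^2)w+uv\bar w.$$
Conjugates play no role below, so we write each term as $fgw$. Split $fg=W+W'$, with $W'=f_{\le N_0}g_{\le N_0}$ and $W=f_{>N_0}g+f_{\le N_0}g_{>N_0}$.

*The case $d\ge4$.* Here $F(u),F(v)\in L^\infty_tL^{2d/(d+2)}$, so $w\in Z:=L^2_tL^{2d/(d-2)}$. We have $\|W\|_{d/2}\lesssim M\eta$ and $\|W'\|_d\le C(M,N_0)$. The Strichartz estimates give
$$\|w\|_Z\le\big(CM\eta+C(M,N_0)T_0^{1/2}\big)\|w\|_Z.\tag{5.1}$$
Hence $w=0$.

*The case $d=3$.* We prove (5.1) for the sum space
$$Z=L^2_tZ_1+L^2_tZ_2,\qquad Z_1=B^{-2/5}_{5,\infty},\qquad Z_2=B^{-1/2}_{6,2}.$$
The norm $\|w\|_Z$ is finite because $H^{1/2}\subset Z_2$.

**Linear estimates.** By the Strichartz estimates, $\mathcal D$ maps $L^2_tB^{-1/2}_{6/5,2}$ and $L^1_tH^{-1/2}$ into $L^2_tZ_2$. We claim that also
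$$\|\mathcal DG\|_{L^2_tZ_1}\lesssim\|G\|_{L^2_tL^1}.\tag{5.2}$$

On $h\le|\tau|\le2h$, the operator $e^{i\tau\Delta}P_N$ maps $L^1$ to $L^\infty_\tau L^\infty_x$ with norm $O(h^{-3/2})$. By the endpoint Strichartz and Bernstein inequalities, it maps $L^2$ to $L^2_\tau L^\infty_x$ with norm $O(N^{1/2})$. By interpolation, it maps $L^{5/4}$ to $L^5_\tau L^\infty_x$ with norm $O(h^{-9/10}N^{1/5})$.

Extend $G$ by zero, and let $\mathcal M(t)^{5/4}$ be the Hardy–Littlewood maximal function of $\|G(t)\|_1^{5/4}$. Duality gives
$$\Big\|\int_h^{2h}e^{i\tau\Delta}P_NG(t-\tau)\,d\tau\Big\|_5\lesssim N^{2/5}(N^2h)^{-1/10}\mathcal M(t).$$
For $0\le\tau\le N^{-2}$, the kernel of $e^{i\tau\Delta}P_N$ has $L^5$ norm $O(N^{12/5})$, so this range contributes $O(N^{2/5}\mathcal M(t))$. Summing over dyadic $h\ge N^{-2}$ yields $\|\mathcal DG(t)\|_{Z_1}\lesssim\mathcal M(t)$. The maximal theorem on $L^{8/5}$ now proves (5.2).

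**The coefficient.** We have
$$\|fg\|_{B^{1/2}_{6/5,2}}+\|fg\|_{B^{2/5}_{5/4,1}}+\|fg\|_{3/2}\lesssim\|f\|_{H^{1/2}}\|g\|_{H^{1/2}}.\tag{5.3}$$
To see this, write $fg=\sum_N(f_Ng_{\le N}+f_{<N}g_N)$. The $N$-th term has frequency $O(N)$, and
$$N^{1/2}\|f_Ng_{\le N}\|_{6/5}\lesssim N^{1/2}\|f_N\|_2\,\|g\|_3,$$
$$N^{2/5}\|f_Ng_{\le N}\|_{5/4}\le\big(N^{1/2}\|f_N\|_2\big)\big(N^{-1/10}\|g_{\le N}\|_{10/3}\big).$$
By Bernstein's inequality, the last factor has $\ell^2$ norm $O(\|g\|_{H^{1/2}})$. The terms $f_{<N}g_N$ are symmetric, and the $L^{3/2}$ bound follows from Hölder's inequality. This proves (5.3). In particular, all three norms of $W$ are $O(M\eta)$.

**The product.** Let $w=w^1+w^2$, and at a fixed time put $z=\|w^1\|_{Z_1}+\|w^2\|_{Z_2}$. Write
$$Ww=\sum_NW_{>N/8}\,w_N+\sum_NW_{\le N/8}\,w_N,$$
where $W_{\le N/8}=0$ for $N<8$. The first sum has $L^1$ norm at most
$$\sum_N\Big(\|W_{>N/8}\|_{5/4}\|w^1_N\|_5+\|W_{>N/8}\|_{6/5}\|w^2_N\|_6\Big)\lesssim M\eta z.$$
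The $N$-th term of the second sum has frequency comparable to $N$, and
$$N^{-1/2}\|W_{\le N/8}w_N\|_{6/5}\lesssim N^{-1/10}\|W_{\le N/8}\|_{30/19}\|w^1\|_{Z_1}+\|W\|_{3/2}\,N^{-1/2}\|w_N^2\|_6.$$
Since $\|W_N\|_{30/19}\lesssim N^{3/5}\|W_N\|_{6/5}$, the right side has $\ell^2$ norm $O(M\eta z)$. So the second sum is $O(M\eta z)$ in $B^{-1/2}_{6/5,2}$.

Finally, $W'w_N$ has frequency comparable to $N$ when $N\gg N_0$, and
$$\|W'w_N\|_2\le C(M,N_0)\big(\|w_N^1\|_5+\|w_N^2\|_6\big).$$
Hence $\|W'w\|_{H^{-1/2}}\le C(M,N_0)z$. Applying the linear estimates and taking the infimum over decompositions of $w$ gives (5.1). ∎

For $d\ne4$ no conserved quantity lies at the critical regularity. We use a Baire category argument in place of the energy argument of [CHS].

**Proposition 5.** *If $\lambda=1$, every weak solution satisfies $u(t)=\Phi_tu(0)$.*

*Proof.* Let $\Sigma\subset[0,T]$ be the set of times at which $u$ is not norm-continuous in $H^{s_c}$. If $t_0\notin\Sigma$, then Lemma 4 applies to $u(t)$ and $\Phi_{t-t_0}u(t_0)$ near $t_0$, so they agree there. In particular $\Sigma$ is closed.

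On an open interval $(a,b)\subset[0,T]\setminus\Sigma$, the function $u$ is therefore a bounded strong solution. By (C), this strong solution extends to $[a,b]$. By weak continuity, the extension equals $u$ at the endpoints. Thus
$$u(t)=\Phi_{t-t'}u(t')\qquad(t,t'\in[a,b]).\tag{5.4}$$

Suppose $\Sigma\ne\emptyset$. The function $\|u(t)\|_{H^{s_c}}$ is lower semicontinuous. By Baire's theorem, its restriction to $\Sigma$ is continuous at some $t_0\in\Sigma$. Together with weak continuity, this shows that $u|_\Sigma$ is norm-continuous at $t_0$.

For $t\in[0,T]$, let $t'$ be a point of $\Sigma$ nearest to $t$. By (5.4), $u(t)=\Phi_{t-t'}u(t')$. As $t\to t_0$ we have $t'\to t_0$, and so $u(t')\to u(t_0)$. By (L), $u(t)\to u(t_0)$. This contradicts $t_0\in\Sigma$.

Hence $\Sigma=\emptyset$, and (5.4) gives the result. ∎

## 6. Endpoint uniqueness for (GP)

The passage from (NLS) to (GP) follows the method of [ALR]. We give the argument in our setting.

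We use the superposition principle [AT, Theorem 7.1]. Suppose a weakly continuous family of probability measures on $\mathbb R^{\mathbb N}$ solves the continuity equation, tested against smooth cylindrical functions, for a Borel vector field whose components are integrable in time and space. Then it is the family of time marginals of a probability measure on continuous paths, concentrated on integral curves of the field.

Let $\gamma$ solve (GP) in $L^\infty_t\mathfrak H^{s_c}$ on $[0,T]$, and set $\tilde\mu_t=(e^{-it\Delta})_\#\mu_t$. Choose an orthonormal basis $(e_j)$ of $L^2$ consisting of Schwartz functions. The coordinates $z_j=\langle e_j,\varphi\rangle$ identify the ball $\mathbb B=\{\|\varphi\|_{H^{s_c}}\le M\}$, with its weak topology, with a compact subset of $\mathbb C^{\mathbb N}$. Define
$$c_j(t,\varphi)=-i\lambda\,\langle e_j,e^{-it\Delta}F(e^{it\Delta}\varphi)\rangle$$
on $\mathbb B$, and $c_j=0$ elsewhere. Each $c_j$ is Borel. It is bounded because $H^{s_c}\subset L^3$.

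Apply $\mathcal U^{(k)}(-t)$ to (GP) and take matrix elements between tensor products of the $e_j$. This gives
$$\int h\,d\tilde\mu_t-\int h\,d\tilde\mu_0=\int_0^t\!\!\int\sum_j\big(c_j\partial_{z_j}h+\bar c_j\partial_{\bar z_j}h\big)\,d\tilde\mu_\tau\,d\tau\tag{6.1}$$
for every monomial $h$ with equal degrees in $z$ and $\bar z$. For all other monomials, both sides vanish by phase invariance. By the Stone–Weierstrass theorem, $\tilde\mu_t$ is weakly continuous. By $C^1$ polynomial approximation, (6.1) holds for all smooth cylindrical $h$.

The superposition principle now yields a path measure $\mathbb P$ with marginals $\tilde\mu_t$. Almost every path lies in $\mathbb B$ at all rational times, and hence at all times. So $\mathbb P$ is concentrated on the set $\mathcal W$ of paths $e^{-it\Delta}u(t)$, where $u$ is a weak solution of (NLS) with values in $\mathbb B$. By Proposition 5, evaluation at time zero, $\mathrm{ev}_0$, is injective on $\mathcal W$. Therefore
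$$\mathbb P(\mathcal K)=\mu_0(\mathrm{ev}_0\mathcal K)\qquad\text{for every compact }\mathcal K\subset\mathcal W.$$

Two solutions with the same initial data have the same $\mu_0$, and we may use the same $M$ for both. By inner regularity their path measures coincide, and so do the solutions. This proves Theorem B. ∎

## References

[ABC] D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).

[ALR] Z. Ammari, Q. Liard, C. Rouffort, *On well-posedness and uniqueness for general hierarchy equations of Gross–Pitaevskii and Hartree type*, arXiv:1802.09041.

[AT] L. Ambrosio, D. Trevisan, *Well-posedness of Lagrangian flows and continuity equations in metric measure spaces*, Anal. PDE 7 (2014).

[CCT] M. Christ, J. Colliander, T. Tao, *Ill-posedness for nonlinear Schrödinger and wave equations*, arXiv:math/0311048.

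[CDS] R. Carles, E. Dumas, C. Sparber, *Multiphase weakly nonlinear geometric optics for Schrödinger equations*, SIAM J. Math. Anal. 42 (2010).

[CH] X. Chen, J. Holmer, *Unconditional uniqueness for the energy-critical nonlinear Schrödinger equation on $\mathbb T^4$*, Forum Math. Pi 10 (2022).

[Ch] M. Christ, *Nonuniqueness of weak solutions of the nonlinear Schrödinger equation*, preprint (2005).

[CHPS] T. Chen, C. Hainzl, N. Pavlović, R. Seiringer, *Unconditional uniqueness for the cubic Gross–Pitaevskii hierarchy via quantum de Finetti*, Comm. Pure Appl. Math. 68 (2015).

[CHS] X. Chen, J. Holmer, S. Shen, *Uniqueness of global weak solutions for the defocusing energy-critical NLS*, arXiv:2611.14175.

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).

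[CP] M. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, arXiv:2503.14699.

[CSZ] X. Chen, S. Shen, Z. Zhang, *The unconditional uniqueness for the energy-supercritical NLS*, arXiv:2104.06592.

[CW] T. Cazenave, F. Weissler, *The Cauchy problem for the critical nonlinear Schrödinger equation in $H^s$*, Nonlinear Anal. 14 (1990).

[FT] G. Furioli, E. Terraneo, *Besov spaces and unconditional well-posedness for the nonlinear Schrödinger equation in $\dot H^s(\mathbb R^n)$*, Commun. Contemp. Math. 5 (2003).

[G] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[HTX] Y. Hong, K. Taliaferro, Z. Xie, *Unconditional uniqueness of the cubic Gross–Pitaevskii hierarchy with low regularity*, SIAM J. Math. Anal. 47 (2015).

[JS] H. Jia, V. Šverák, *Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?*, J. Funct. Anal. 268 (2015).

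[KM] C. Kenig, F. Merle, *Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions*, Trans. Amer. Math. Soc. 362 (2010).

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[KV] R. Killip, M. Visan, *Energy-supercritical NLS: critical $\dot H^s$-bounds imply scattering*, Comm. Partial Differential Equations 35 (2010); arXiv:0812.2084.

[LZ] Y. Luo, J. Zheng, *Unconditional uniqueness for the cubic nonlinear Schrödinger equation in $\dot H^{1/2}(\mathbb R^3)$*, arXiv:2610.06501.

[P] Q. Peng, *Sharp non-uniqueness of singular solutions to the one-dimensional periodic cubic nonlinear Schrödinger equation*, arXiv:2608.07866.

[RV] E. Ryckman, M. Visan, *Global well-posedness and scattering for the defocusing energy-critical nonlinear Schrödinger equation in $\mathbb R^{1+4}$*, Amer. J. Math. 129 (2007).

[T] T. Tao, *Global existence and uniqueness results for weak solutions of the focusing mass-critical nonlinear Schrödinger equation*, Anal. PDE 2 (2009).
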